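\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\allowdisplaybreaks

\let\phi=\varphi
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ZP}{\mathbb Z_+}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\XF}{\mathbb X_{\mathrm F}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
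\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm e}
\newcommand{\ud}{\mathrm d}
\newcommand{\hg}{\hat\gamma}

\title{Tracy--Widom fluctuations in heterogeneous\\ semi-infinite exclusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a semi-infinite exclusion process on $\Z$, started from a
close-packed configuration, in which every particle has its own left and right
jump rates. The rates are arbitrary, subject to boundedness and a uniform
ballisticity condition. We prove that in the rarefaction fan behind the leftmost
particle, positions have GUE Tracy--Widom fluctuations of order $t^{1/3}$, with
explicit centring and scale. Such a limit was known in the exactly solvable cases
of identical particles and of totally asymmetric jumps. We bound the system on
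one side by a totally asymmetric process, built from the Green function of the
customer random walk, and on the other by the stochastic heat equation. The two
bounds have the same limit.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\subsection{Fluctuations behind the leftmost particle}
\label{sec:intro-main}

Place particles, labelled by $\N:=\{1,2,\ldots\}$, at sites
$X_1<X_2<\cdots$ of $\Z$. Particle~$k$ tries to step to the left at rate $a_k$
and to the right at rate $b_k$, and an attempt fails if the target site is
occupied. Write $\eta_k(t):=X_{k+1}(t)-X_k(t)-1$ for the $k$th gap, and $\XF$ for
the set of configurations with only finitely many non-zero gaps. We make the same
standing assumption as Menshikov, Popov and Wade~\cite{MPW26}.

\begin{description}
\item[(A)] For some $B<\infty$, all the $a_k$ and $b_k$ lie in $(0,B]$.
\end{description}

The quantities that govern our results are
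\begin{equation}
\label{eq:g-def}
g_k:=\frac1{a_{k+1}}+\frac{b_{k+1}}{a_{k+1}a_{k+2}}
+\frac{b_{k+1}b_{k+2}}{a_{k+1}a_{k+2}a_{k+3}}+\cdots,
\qquad k\in\ZP:=\N\cup\{0\}.
\end{equation}
If the gaps have a product-geometric invariant law and $X(0)\in\XF$, then each
fixed particle has asymptotic speed $v_0=-1/g_0$ \cite{MPW25,MPW26}. The
paper~\cite{MPW26} goes beyond this law of large numbers for the leftmost
particle, mainly when $v_0=0$. We look at the ballistic case, in the following
uniform sense.

\begin{description}
\item[(B)] It holds that $v_*:=1/\sup_{k\in\ZP}g_k>0$.
\end{description}

Here the pack unravels, and at time $t$ the particles with labels of order $t$
form a rarefaction fan. For identical particles, Tracy and Widom~\cite{TW09}
proved by Bethe ansatz that positions in the fan have fluctuations of order
$t^{1/3}$, with limit law the GUE Tracy--Widom distribution $F_2$.
Kardar--Parisi--Zhang (KPZ) universality predicts that this does not depend on the
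model being exactly solvable. Our main result confirms the prediction for all
rates satisfying (A) and (B).

\begin{theorem}
\label{thm:main}
Suppose that Conditions {\rm(A)} and {\rm(B)} hold, and that $X(0)\in\XF$. Let
$v=v(n)$ stay in a compact subset of $(0,v_*)$, put $\rho_k:=vg_k$, and define
\begin{equation}
\label{eq:constants}
t:=\frac1v\sum_{k=1}^{n-1}\frac{\rho_k}{(1-\rho_k)^2},\qquad
h:=\sum_{k=1}^{n-1}\frac{\rho_k^2}{(1-\rho_k)^2},\qquad
\sigma^3:=\sum_{k=1}^{n-1}\frac{\rho_k^2}{(1-\rho_k)^3},
\end{equation}
all of which are of order $n$. Then, for every $u\in\R$,
\[
\lim_{n\to\infty}\IP\Bigl[\frac{X_n(t)-n+h}{\sigma}\le u\Bigr]=F_2(u).
\]
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item
Given (A), Condition (B) holds whenever $\inf_k(a_k-b_k)>0$. It also allows some
particles to drift to the right. No stationarity or averaging property of the
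rates is assumed, so there need not even be a hydrodynamic limit. For bounded
i.i.d.\ rates with $a_k-b_k$ bounded below by a positive constant, the theorem is
a quenched limit theorem valid in almost every environment.

\item
The parameter $v$ is the local speed of particle $n$ at time $t$. The
restriction $v<v_*$ keeps that particle out of the queue behind a slow particle,
where fluctuations can be Gaussian already in the totally asymmetric
case~\cite{BBP05}.

\item
For constant rates, Theorem~\ref{thm:main} is the theorem of~\cite{TW09}. For
totally asymmetric systems ($b_k\equiv0$) the result is due to
Johansson~\cite{Joh00} when $a_k$ is constant, and follows
from~\cite{BBP05,DW09,EK07,Ona08} in general; we use that case as an input. These
proofs start from exact formulas, and none is known when jumps go in both
directions at particle-dependent rates. For such systems, the earlier results
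that we know concern stability, speeds, hydrodynamics and local equilibrium:
see~\cite{BFL96,BMRS20,MPW25,MPW26,MPW26b} and the references there.

\item
For homogeneous systems, the exponent $1/3$ was obtained by coupling
in~\cite{BS10}, and process-level scaling limits are studied
in~\cite{QS23,ACH24}. Weakly asymmetric systems, including some that are not
exactly solvable, converge to the KPZ equation~\cite{BG97,DT16}. In
Theorem~\ref{thm:main} the rates are fixed as $t\to\infty$.
\end{enumerate}
\end{remarks}

Our proof uses the fact that the close-packed configuration is extremal, and so
leaves the following question open.

\begin{problem}
Under (A) and (B), does the system converge to the KPZ fixed point from general
initial configurations?
\end{problem}

\subsection{Introducing the totally asymmetric companion}
\label{sec:intro-companion}

Regard $\eta_k$ as the number of customers in queue $k$ of a Jackson network.
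Customers arrive at queue~$1$ at rate $a_1$. A non-empty queue $k$ sends a
customer to queue $k+1$ at rate $a_{k+1}$, and to queue $k-1$ (out of the
network, if $k=1$) at rate $b_k$. The birth-and-death chain on $\ZP$ with these
rates is the \emph{customer random walk} of~\cite{MPW26}, and $g_k$ is the
expected total time that it spends at $k$, started from $0$. We compare the
network with a tandem in which customers receive the same mean service at each
queue in a single visit.

\begin{definition}[Companion process]
Let $X^0$ be the exclusion process started from $X^0_k(0)=k-1$ in which particle
$k$ jumps only to the left, at rate $1/g_{k-1}$.
\end{definition}

The known results on totally asymmetric systems give the following.

\begin{proposition}
\label{prop:known}
The conclusion of Theorem~\ref{thm:main} holds with $X^0$ in place of $X$.
\end{proposition}

At a fixed time, the two processes agree on the scale of their fluctuations.

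\begin{theorem}
\label{thm:coupling}
Suppose that Conditions {\rm(A)} and {\rm(B)} hold, and that $X_k(0)=k-1$. For
each $t$ there is a coupling in which $X_k(t)\le X^0_k(t)$ for all $k\in\N$. In
any such couplings, with $n$ and $t$ as in Theorem~\ref{thm:main},
$t^{-1/3}(X^0_n(t)-X_n(t))\to0$ in probability.
\end{theorem}

Thus joint limit laws of finitely many particles in the fan, at one time, pass
from $X^0$ to $X$. For example, if $a_k-b_k$ is a positive constant, then $X^0$ is
homogeneous, and $X$ inherits its Airy$_2$ limit~\cite{BF08}, whatever the $b_k$.

The paper is arranged as follows. In \S\ref{sec:comparison} we show that the law
of $X(t)$ has a monotone density with respect to a product measure, and deduce
that $X$ is faster than $X^0$. We also obtain tightness on the scale $t^{1/3}$,
and a form of local equilibrium. In \S\ref{sec:she} the same monotonicity is used
to show that $X$ is slower than a KPZ equation whose viscosity is a small multiple
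of $t^{1/3}$. The Tracy--Widom asymptotics of that equation~\cite{ACQ11} complete
the proof.

We end the introduction with some notation and the deduction of
Proposition~\ref{prop:known}. For $0\le w<v_*$ let
\[
m_k(w):=\frac{wg_k}{1-wg_k},\qquad M_n(w):=\sum_{k=1}^{n-1}m_k(w).
\]
Then \eqref{eq:constants} reads
\begin{equation}
\label{eq:constants2}
t=M_n'(v),\qquad h=vt-M_n(v)=\max_w\{wt-M_n(w)\},\qquad
2\sigma^3=v^2M_n''(v).
\end{equation}
Note that $1/B\le g_k\le1/v_*$. Hence, on compact subsets of $[0,v_*)$, each
derivative of $m_k$ is bounded above and below by positive constants that do not
depend on $k$.

\begin{proof}[Proof of Proposition~\ref{prop:known}]
The time $G$ of the $N$th jump of $X^0_n$ is a last-passage time with exponential
weights. By~\cite{BBP05,DW09} it has the law of the largest eigenvalue of $YY^*$,
where $Y$ is an $n\times N$ matrix of independent centred complex Gaussians,
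those in row $k$ having variance $g_{k-1}$. Let $w_0$ minimize
\[
f(w):=\frac Nw+\sum_{k=0}^{n-1}\frac{g_k}{1-wg_k},\qquad 0<w<1/\max_{k<n}g_k.
\]
The theorem of El~Karoui~\cite{EK07}, extended to $N<n$ by Onatski~\cite{Ona08},
says that $(G-f(w_0))/(f''(w_0)/2)^{1/3}$ converges in law to $F_2$, provided
that $N/n$ and the $g_k$ stay in compact subsets of $(0,\infty)$ and
$\limsup w_0\max_{k<n}g_k<1$.

Take $N=h-u\sigma+O(1)$. We have $f(w)=t+w^{-1}(N+m_0(w)-wt+M_n(w))$, so
\eqref{eq:constants2} gives $w_0=v+O(t^{-2/3})$, $f(w_0)=t-u\sigma/v+O(1)$, and
$f''(w_0)/2\sim(\sigma/v)^3$. Hence $\IP[G\le t]\to F_2(u)$. Finally, $G\le t$ if
and only if $X_n^0(t)\le n-1-N$.
\end{proof}

\section{Comparison estimates}
\label{sec:comparison}

\subsection{Overview}

Take $X_k(0)=k-1$, and let $H_k(t):=k-1-X_k(t)$ be the leftward displacement of
particle~$k$. Define $H^0$ from $X^0$ in the same way. Then $H$ is a
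non-explosive Markov chain, started at $0$, on the countable set $\bbH$ of
non-increasing, eventually zero, integer sequences $x$. Its gaps are
$\eta_k=x_k-x_{k+1}$. In the graphical construction, the two clocks of particle
$k$ act by
\begin{equation}
\label{eq:maps}
x_k\mapsto\min(x_k+1,x_{k-1}),\qquad x_k\mapsto\max(x_k-1,x_{k+1}),
\end{equation}
where $x_0:=\infty$. These maps preserve the coordinatewise order and commute with
adding a constant, so they do not increase sup-norm distances. In particular,
another starting point in $\XF$ changes all positions by a bounded amount, and it
is enough to treat $X_k(0)=k-1$.

Put $\lambda_k:=b_kg_k$. This sequence is bounded, and
$a_kg_{k-1}=1+\lambda_k$ by~\eqref{eq:g-def}. With $\gamma_0:=1/g_0$ and
$\gamma_k:=\mathbf 1\{\eta_k>0\}/g_k$ for $k\in\N$, the generator of $H$ is
\[
\cL f(x)=\sum_{k\in\N}\Bigl((1+\lambda_k)\gamma_{k-1}\bigl[f(x+e_k)-f(x)\bigr]
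+\lambda_k\gamma_k\bigl[f(x-e_k)-f(x)\bigr]\Bigr),
\]
where $e_k$ is the $k$th unit vector. Setting all the $\lambda_k$ to zero gives
the generator of $H^0$. We write $f^{+k}(x):=f(x+e_k)$ and
$\nabla_kf:=f^{+k}-f$; these are only used where $\gamma_{k-1}>0$.

For $0<w<v_*$, the \emph{$w$-system} is obtained by reducing $a_1$ to
$w(1+\lambda_1)$. This makes $\gamma_0=w$, and does not change $g_k$ or
$\lambda_k$ for $k\ge1$. Let $\nu_w$ be the law of independent gaps with
$\IP[\eta_k\ge j]=(wg_k)^j$, so that $\eta_k$ has mean $m_k(w)$. Under $\nu_w$
every particle of the $w$-system has mean leftward velocity $w$. Thus the traffic
equation holds, and $\nu_w$ is invariant for the gaps of the $w$-system
\cite[Proposition~1.6]{MPW25}.

Fix a compact interval $\cV\subset(0,v_*)$, which we may enlarge slightly when
needed. Call $(n,t)$ \emph{regular} if $t=M_n'(v)$ for some $v=v(n,t)\in\cV$,
and define $h=h(n,t)$ by~\eqref{eq:constants2}. Since $h$ is a maximum,
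\begin{equation}
\label{eq:h-increment}
m_k(v(k+1,t))\le h(k,t)-h(k+1,t)\le m_k(v(k,t)).
\end{equation}
Estimates are for large $t$, with constants $c,C\in(0,\infty)$ that are uniform
over regular pairs. A quantity is \emph{negligible} if it is $O(t^{-p})$ for every
$p$. An event holds \emph{with overwhelming probability} (w.o.p.) if its
complement has negligible probability.

We show in \S\S\ref{sec:lower}--\ref{sec:upper} that
$\IE|H_n(t)-h|\le Ct^{1/3}$, and deduce local equilibrium in \S\ref{sec:local}.

\subsection{Lower bound: comparison with tandem queues}
\label{sec:lower}

Define a measure on $\bbH$ by $\mu(x):=\prod_{k\in\N}(g_k/g_0)^{\eta_k}$. Whenever
$x$ and $x+e_k$ are in $\bbH$,
\begin{equation}
\label{eq:balance}
\mu(x)\gamma_{k-1}(x)=\mu(x+e_k)\gamma_k(x+e_k).
\end{equation}
The next lemma underlies both halves of the proof. A monotone density of this kind
is also the basis of the censoring inequality of Peres and Winkler~\cite{PW13}.

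\begin{lemma}
\label{lem:ibp}
For $s>0$, the function $f_s(x):=\IP[H(s)=x]/\mu(x)$ is non-increasing.
Consequently there are functions $\Delta_k$, depending on $s$, with
$0\le\Delta_k\le\gamma_{k-1}$, such that for bounded $W$ depending on finitely
many coordinates,
\begin{align}
\label{eq:ibp}
\IE[\gamma_kW]&=\IE\bigl[(\gamma_{k-1}-\Delta_k)W^{+k}\bigr],\\
\label{eq:generator}
\IE[\cL W]&=\sum_{k\in\N}\IE\bigl[(\gamma_{k-1}+\lambda_k\Delta_k)\nabla_kW\bigr],
\end{align}
where all functions are evaluated at $H(s)$.
\end{lemma}

\begin{proof}
Let $H^*$ be the chain that jumps from $x$ to $x-e_k$ at rate
$(1+\lambda_k)\gamma_k$, and to $x+e_k$ at rate $\lambda_k\gamma_{k-1}$.
By~\eqref{eq:balance} these are the rates of $H$ reversed with respect to $\mu$.
In every state, the total jump rate of $H$ exceeds that of $H^*$ by
$\sum_k(\gamma_{k-1}-\gamma_k)=\gamma_0$. Reversing paths therefore gives
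\[
f_s(x)=\re^{-\gamma_0s}\,\IP[H^*(s)=0\mid H^*(0)=x]>0.
\]
This is non-increasing in $x$, because $H^*$ is also built from the
maps~\eqref{eq:maps} and $0$ is the least element of $\bbH$.

Put $\Delta_k:=\gamma_{k-1}(1-f_s^{+k}/f_s)$. The substitution $x\mapsto x+e_k$
and~\eqref{eq:balance} give~\eqref{eq:ibp}. Applying~\eqref{eq:ibp} to the second
term of $\cL W$ gives~\eqref{eq:generator}.
\end{proof}

The generators of $H$ and $H^0$ differ by a $\mu$-symmetric operator. Quastel and
Sarkar~\cite{QS23} estimate differences of this type by Dirichlet forms. Here the
difference has a sign.

\begin{lemma}
\label{lem:domination}
For every $t$, the sequence $H(t)$ stochastically dominates $H^0(t)$.
\end{lemma}

\begin{proof}
Let $W$ be a bounded non-decreasing function of $x_1,\ldots,x_N$. So is
$W_r(x):=\IE[W(H^0(r))\mid H^0(0)=x]$, since the first $N$ particles of $X^0$ do
not feel the others. By~\eqref{eq:generator},
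\[
\frac{\ud}{\ud s}\IE W_{t-s}(H(s))
=\sum_k\lambda_k\IE[\Delta_k\nabla_kW_{t-s}]\ge0 .
\]
Hence $\IE W(H(t))\ge\IE W(H^0(t))$. A general bounded non-decreasing $W$ is the
pointwise limit of $W(x_1,\ldots,x_N,0,0,\ldots)$.
\end{proof}

The next bound comes from an identity of Rains~\cite{Rai00}, which we derive by
the change of measure of Emrah, Janjigian and Sepp\"al\"ainen~\cite{EJS23}.

\begin{lemma}
\label{lem:lower}
For $n\ge2$, $0<w<v_*$ and $0<q<1$,
\begin{equation}
\label{eq:rains}
\IE\, q^{H_n(t)}\le
\exp\Bigl(-\int_{qw}^w\bigl(ut-M_n(u)\bigr)\frac{\ud u}u\Bigr).
\end{equation}
In particular, $\IE(h-H_n(t))^+\le Ct^{1/3}$ for regular $(n,t)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:domination} it suffices to consider $H_n^0(t)$, the number of
departures from a tandem of queues $1,\ldots,n-1$ with service rates $1/g_k$. Thin
the arrivals to rate $w$, and start the queues from $\nu_{qw}$. Let $N_0$ be the
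initial number of customers, and $N_1$ the number of departures by time $t$. Order
preservation gives $H^0_n(t)\ge N_1-N_0$. The initial law has density
$q^{N_0}\prod_{k=1}^{n-1}\frac{1-qwg_k}{1-wg_k}$ with respect to $\nu_w$. Under
$\nu_w$, Burke's theorem~\cite{Bur56} shows that $N_1$ is Poisson with mean $wt$.
So
\[
\IE\,q^{N_1-N_0}=\re^{(q-1)wt}\prod_{k=1}^{n-1}\frac{1-qwg_k}{1-wg_k},
\]
which is the right-hand side of~\eqref{eq:rains}. Taking $w=v$ and
$q=\exp(-t^{-1/3})$, we have $ut-M_n(u)\ge h-Ct^{1/3}$ in the integral. Thus
$\IE\exp(t^{-1/3}(h-H_n(t)))\le C$.
\end{proof}

\subsection{Upper bound: using product measures}
\label{sec:upper}

\begin{proposition}
\label{prop:tight}
For regular $(n,t)$, we have $\IE|H_n(t)-h(n,t)|\le Ct^{1/3}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lower} it is enough to show that $\IE H_n(t)\le h+Ct^{1/3}$.

\emph{Step 1: a slow leftmost particle.}
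We first treat the $\bar w$-system, for a fixed $\bar w\in(\max\cV,v_*)$. Let
$\psi(w):=w+(w-v)^2/(4B)$, so that $1/2\le\psi'\le3/2$ on $[0,\bar w]$. Set
\[
\hat h_k(s):=\max_{0\le w\le\bar w}\{s\psi(w)-M_k(w)\}.
\]
For $k\ge2$ the ratio $r_k:=M_k'/\psi'$ is of order $k$. It satisfies
$0\le\log(r_{k+1}/r_k)\le C/k$, and $(\log r_k)'\ge1/B$ because
$m_j''/m_j'\ge2/B$. So the maximizer $w_k=w_k(s)$ is unique: it solves
$r_k(w)=s$ if that is possible, and is an endpoint otherwise. It follows that
$w_k=\bar w$ for $k\le\max(1,cs)$, that $w_k=0$ for $k\ge Cs+2$, and that
\begin{equation}
\label{eq:w-steps}
0\le w_k-w_{k+1}\le C/(1+s),\qquad \hat h_k'(s)=\psi(w_k).
\end{equation}
Also $r_n(v)=t$, so $\hat h_n(t)=h$.

As in~\eqref{eq:h-increment}, $\hat m_k:=\hat h_k-\hat h_{k+1}$ equals $m_k(u_k)$
for some $u_k\in[w_{k+1},w_k]$. Put $u_0:=\bar w$. Let $\hat\nu_s$ be the law on
$\bbH$ of independent geometric gaps with means $\hat m_k(s)$. Then $\hat\nu_0$ is
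concentrated at $0$, and $\hat\nu_t[x_n]=h-t\psi(0)$.

Let $G_r(x):=\IE[H_n(r)\mid H(0)=x]$. Write $x^{(k)}:=x+e_1+\cdots+e_k$ for the
state with an extra customer in queue $k$, with $x^{(0)}:=x$, and set
$\pi_k(x):=G_{t-s}(x^{(k)})-G_{t-s}(x^{(k-1)})$. By order preservation
$\pi_k\ge0$. Moreover $\pi_1+\cdots+\pi_k$ is the probability that a second-class
customer started in queue $k$ is in a queue of index at least $n$ after time
$t-s$. Since the rates are bounded, $\sum_k\pi_k=1$.

The geometric law gives $\hat\nu_s[\gamma_kW]=u_k\hat\nu_s[W(x^{(k)})]$, whence
\[
\hat\nu_s[\cL G_{t-s}]
=\sum_k\hat\nu_s[\pi_k]\bigl((1+\lambda_k)u_{k-1}-\lambda_ku_k\bigr)
\le\sum_k\hat\nu_s[\pi_k]\,w_k+\frac C{1+s}.
\]
For a geometric variable $\eta$ with mean $m$ one has
$\frac{\ud}{\ud m}\IE f(\eta)=\IE[\frac{\eta+1}{m+1}(f(\eta+1)-f(\eta))]$. Hence
\[
(\partial_s\hat\nu_s)[G_{t-s}]
=\sum_k\hat\nu_s\bigl[\pi_k\bigl(\psi(w_k)-\psi(0)+\Xi_k\bigr)\bigr],
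\qquad
\Xi_k:=\sum_{j\ge k}\hat m_j'(s)\frac{\eta_j-\hat m_j}{\hat m_j+1}.
\]
Choose $k_0$ with $|w_{k_0}-v|\le C/(1+s)$. As $\Xi_{k_0}$ is centred and
$\sum_k\pi_k=1$,
\begin{equation}
\label{eq:supersolution}
\frac{\ud}{\ud s}\hat\nu_s[G_{t-s}]+\psi(0)\ge
-\hat\nu_s\Bigl[\max_k\Bigl(|\Xi_k-\Xi_{k_0}|-\frac{(w_k-v)^2}{4B}\Bigr)\Bigr]
-\frac C{1+s}.
\end{equation}
The summands of $\Xi_k$ are independent. By~\eqref{eq:w-steps} and Doob's
inequality, for $d\ge d_0:=(1+s)^{-1/3}$ the maximum of $|\Xi_k-\Xi_{k_0}|$ over
$\{k:|w_k-v|\le d\}$ has second moment at most $Cd/(1+s)$. So the labels with
$|w_k-v|\le d_0$ contribute at most $C(1+s)^{-2/3}$ to the expected maximum
in~\eqref{eq:supersolution}. Using $y-z\le y^2/z$ for $y,z>0$, those with
$d/2<|w_k-v|\le d$ contribute at most $C/(d(1+s))$. Summing over $d=2^id_0$, we see
that the right-hand side of~\eqref{eq:supersolution} is at least $-C(1+s)^{-2/3}$.
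Integration over $[0,t]$ gives $h-G_t(0)\ge-Ct^{1/3}$, as required.

\emph{Step 2: concavity in $a_1$.}
Let $J_k:=\int_0^t\IE\gamma_k(H(s))\,\ud s$. For $k\ge1$, the expected number of
services at queue $k$ by time $t$ is $(a_{k+1}+b_k)g_kJ_k$. We claim that this is
a non-decreasing concave function of $a_1$. (Compare the use of second-class
particles in~\cite{BS10}.)

Give each queue a Poisson service clock, whose rings carry independent routing
marks. By the perturbation formula for Poisson processes~\cite[Ch.~19]{LP17}, the
derivative in $a_1$ is the integral over $s\in[0,t]$ of the expected number of
services at queue $k$, by time $t$, of a second-class customer arriving at time
$s$. This customer moves only at rings that find no first-class customer in its
queue. The marks at such rings do not affect the first-class process, so we may
instead give the customer a route sampled independently in advance. Now increase
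$a_1$, keeping the clocks, the marks and this route. First-class queues can only
lengthen, so the set of usable rings shrinks, and each step of the route is
completed no earlier. The derivative is therefore non-increasing, which proves the
claim.

\emph{Step 3: the original system.}
For every value of $a_1$,
\begin{equation}
\label{eq:H-J}
\IE H_k(t)=(1+\lambda_k)J_{k-1}-\lambda_kJ_k .
\end{equation}
By~\eqref{eq:ibp} with $W=1$ we have $J_k\le J_{k-1}$, so $J_{k-1}\le\IE H_k(t)$.
Iterating~\eqref{eq:H-J} writes $J_{k-1}$ as a convex combination of
$\IE H_k(t),\ldots,\IE H_{k+N-1}(t)$ and $J_{k+N-1}$, the last with weight at most
$\re^{-cN}$. Thus $J_{k-1}\ge(1-\re^{-cN})\IE H_{k+N}(t)$. Take
$N=\lfloor t^{1/3}\rfloor$. By Step~1, Lemma~\ref{lem:lower}
and~\eqref{eq:h-increment}, both $J_{n-1}$ and $J_n$ equal $h+O(t^{1/3})$ in the
$\bar w$-system. Apply this for two distinct values of $\bar w$. By Step~2 the
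same estimate holds at the original, larger, value of $a_1$,
and~\eqref{eq:H-J} completes the proof.
\end{proof}

\subsection{Local equilibrium}
\label{sec:local}

We use an interface argument of the kind found in~\cite{BMRS20}.

\begin{lemma}
\label{lem:sandwich}
Fix $R>1$. Let $v\in\cV$, $s\in[t/R,t]$ and $t^{-0.248}\le\delta\le t^{-0.2}$.
For some $C=C(R)$, we can couple $\eta(s)$ with $\eta^\pm\sim\nu_{v\pm C\delta}$
so that, w.o.p.,
\[
\eta_k^-\le\eta_k(s)\le\eta_k^+\quad
\text{for all $k$ with }|M_k'(v)-s|\le2\delta t.
\]
\end{lemma}

\begin{proof}
Delete the clocks of all particles with labels above $t^2$. For each other
particle, keep only its first $\lfloor t^{0.001}\rfloor$ rings in each unit time
interval. W.o.p.\ this does not affect $H(s)$, and it changes $\IE H_k(s)$ by
$o(1)$. The maps~\eqref{eq:maps} do not increase distances, so resampling one time
interval now changes $H_k(s)$ by at most $2t^{0.001}$. The bounded differences
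inequality and Proposition~\ref{prop:tight} show that, for regular $(k,s)$,
\begin{equation}
\label{eq:concentration}
|H_k(s)-h(k,s)|\le t^{0.502},\quad\text{w.o.p.}
\end{equation}

Run the gaps $\eta^w$ of the $w$-system from $\nu_w$, with the same clocks as
$\eta$ but thinned arrivals. Initially $\eta\le\eta^w$. Discrepancies move by
nearest-neighbour steps, opposite ones annihilate, and excess customers of $\eta$
enter only at queue~$1$. So there are never $i<j$ with $\eta_i<\eta_i^w$ and
$\eta_j>\eta^w_j$.

Let $I$ consist of the $\lfloor\delta t\rfloor$ labels immediately below the range
in the lemma. For $k$ in or next to $I$ we have $|v(k,s)-v|\le C_1\delta$. Take
$w=v+(C_1+1)\delta$. By~\eqref{eq:h-increment}, \eqref{eq:concentration} and
independence under $\nu_w$, w.o.p.
\[
\sum_{k\in I}\bigl(\eta^w_k(s)-\eta_k(s)\bigr)\ge c\delta^2t-3t^{0.502}>0 .
\]
Then $\eta_i(s)<\eta^w_i(s)$ for some $i\in I$, so $\eta(s)\le\eta^w(s)$ at all
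larger labels. The lower bound is obtained in the same way, using the labels
immediately above the range.
\end{proof}

\section{Comparison with the stochastic heat equation}
\label{sec:she}

We pair an exponential transform of $H$, like the one used for weakly asymmetric
systems in~\cite{BG97,DT16}, with an independent solution of a stochastic heat
equation run backwards in time, as in Mytnik's exponential duality~\cite{Myt98}.
The pairing is not a duality here, because the particle system has far less
viscosity than the equation. However, Lemma~\ref{lem:ibp} gives the defect a sign,
and the defect is large enough to absorb the error terms.

\subsection{The exponential transform}
\label{sec:transform}

Fix $R>1$, and let $(n,t)$ be regular, with $v=v(n,t)$. Constants may now depend
on $R$, unless we say otherwise. Set
\begin{gather*}
\theta:=(R/t)^{1/3},\qquad q:=1-\theta,\qquad \bar v:=vq^{-1/2},\qquad
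s_0:=\theta^{-3}=t/R,\\
\delta:=\theta^{0.74},\qquad \ell:=\theta^{-1.7},\qquad L:=\theta^{-1.72},\qquad
L_1:=\theta^{-1.725}.
\end{gather*}
We will often use $\theta\ell\delta=\theta^{0.04}$,
$(\theta\ell)^{-1}=\theta^{0.7}$ and $\theta\delta^2=\theta^{2.48}$. For
$s\in[s_0,t]$ define the following functions of $x$, to be evaluated at $H(s)$:
\[
\phi_k:=q^{x_k}\exp\int_{q\bar v}^{\bar v}\bigl(ws-M_k(w)\bigr)\frac{\ud w}w,
\qquad d_k:=\phi_{k+1}-\phi_k,\qquad \hg_k:=\gamma_k-\bar v .
\]
Then
\begin{equation}
\label{eq:phi}
\partial_s\phi_k=\theta\bar v\phi_k,\qquad
\frac{\phi_{k+1}}{\phi_k}=q^{-\eta_k}\frac{1-\bar vg_k}{1-q\bar vg_k}
=\frac{q^{-\eta_k}}{1+\theta m_k(\bar v)} .
\end{equation}
Define also
\[
\kappa_k:=\frac{g_k}{1-\bar vg_k},\qquad
\omega_k:=\frac{\kappa_k}{1-q\bar vg_k},\qquad y_k:=\omega_1+\cdots+\omega_k .
\]
The $\kappa_k$ and $\omega_k$ lie between positive constants, and
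\begin{equation}
\label{eq:y}
y_k=M_k'(v)+O(1+\theta^2k),\qquad 2\kappa_k\omega_k=m_k''(v)+O(\theta).
\end{equation}

Write $\nabla_k^*W:=\gamma_{k-1}W^{+k}-\gamma_kW$. The basic algebraic identity is
\begin{equation}
\label{eq:identity}
\hg_{k-1}\bigl(\theta\omega_k\phi_k+\kappa_kd_k\bigr)-d_k
=\nabla_k^*\bigl(\kappa_k\phi_{k+1}(1-q^{\eta_k})\bigr).
\end{equation}
To check it, put $\kappa_k':=qg_k/(1-q\bar vg_k)=\kappa_k-\theta\omega_k$.
By~\eqref{eq:phi}, the right-hand side equals
\[
\gamma_{k-1}(\kappa_k\phi_{k+1}-\kappa_k'\phi_k)
-(1+\bar v\kappa_k)\phi_{k+1}+(1+\bar v\kappa_k')\phi_k,
\]
which rearranges to the left-hand side.

\begin{lemma}
\label{lem:regular}
The following hold uniformly in $s\in[s_0,t]$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $k\ge2$ we have $\IE\phi_k\le1$. If $\delta t/4\le|y_k-s|\le2\delta t$,
then $\IE\phi_k$ is negligible.\item Let $\theta^{-1}\le N\le\theta^{-1.73}$, let $I$ be an interval of at most
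$N$ labels with $|y_k-s|\le\delta t$, and let $f_k\in[-1,1]$ be deterministic.
Uniformly in these choices, w.o.p.\ $\max_{k\in I}\eta_k\le\theta^{-0.01}$ and
\[
\Bigl|\sum_{k\in I}f_k\hg_k\Bigr|\le C(\delta N+N^{0.55}),\qquad
\Bigl|\sum_{k\in I}f_kd_k\Bigr|\le C\theta(\delta N+N^{0.55})\phi_{\min I}.
\]
\end{enumerate}
\end{lemma}

Note that $N^{0.55}\le\delta N$ when $N\ge c\ell$. Taking $f_k=1$ in~(b) shows
that, w.o.p., for labels $j,k$ in the range considered there,
\begin{equation}
\label{eq:flat}
\phi_j=(1+O(\theta^{0.01}))\phi_k\quad\text{whenever }|j-k|\le CL_1 .
\end{equation}

\begin{proof}
(a) The first claim is~\eqref{eq:rains} with $w=\bar v$. For the second, the
function $u\mapsto us-M_k(u)$ has derivative of modulus at least $\delta t/5$ at
$v$, and second derivative $O(t)$. So~\eqref{eq:rains} with
$w=\bar v\re^{\pm c\delta}$, for small $c$ and the appropriate sign, gives
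$\IE\phi_k\le\exp(-c'\theta\delta^2t)$. Here $\theta\delta^2t\ge\theta^{-0.5}$.

(b) Take $\eta^\pm$ from Lemma~\ref{lem:sandwich}. Each has independent
coordinates with exponential tails. So w.o.p.\ $\eta_k^+\le\theta^{-0.01}$ on $I$,
and
\[
\sum_{k\in I}(\eta_k-\eta_k^-)\le\sum_{k\in I}(\eta_k^+-\eta_k^-)\le CN',
\qquad N':=\delta N+N^{0.55}.
\]
The first sum in (b) is $O(N')$ for $\eta^-$ by Hoeffding's inequality, and hence
also for $\eta$.

For the second sum, define $\tilde\phi$ by~\eqref{eq:phi} with $\eta^-$ in place
of $\eta$, and with $\tilde\phi_{\min I}=1$. Then
$\tilde\phi_{k+1}=\tilde\phi_k(1+\theta\xi_k)$ with independent $\xi_k$. After
truncating $\eta_k^-$ at $\theta^{-0.01}$, these satisfy
$|\xi_k|\le C\theta^{-0.01}$ and $|\IE\xi_k|\le C\delta$. By Azuma's inequality,
w.o.p.\ all partial sums of $f_k(\tilde\phi_k\wedge2)\xi_k$ are $O(N')$. Since
$\theta N'\to0$, the case $f_k=1$ shows that $\tilde\phi$ stays below $2$. Thus
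all partial sums of $f_k(\tilde\phi_{k+1}-\tilde\phi_k)$ are $O(\theta N')$.
Finally, $\phi_k=\phi_{\min I}\tilde\phi_k\Gamma_k$, where $\Gamma_k$ increases
from $1$ to at most $1+C\theta N'$. Hence
\[
\sum_{k\in I}\frac{f_kd_k}{\phi_{\min I}}
=\sum_{k\in I}\Gamma_kf_k(\tilde\phi_{k+1}-\tilde\phi_k)
+\sum_{k\in I}f_k\tilde\phi_{k+1}(\Gamma_{k+1}-\Gamma_k)=O(\theta N'),
\]
by Abel summation in the first sum.
\end{proof}

\subsection{The dual field}
\label{sec:dual}

We first replace the rough coefficient $\kappa_k$ by a smooth one. Let
$\kappa(y):=\kappa_k$ on $(y_{k-1},y_k]$, where $y_0:=0$, and
$\kappa(y):=\kappa_1$ for $y\le0$. A \emph{cell} is an interval
$(i\ell,(i+1)\ell]$ with $i\in\Z$. A \emph{block} is the set of labels $k$ for
which $y_k$ lies in a given cell.

\begin{lemma}
\label{lem:A}
There is a smooth $A:\R\to[c,C]$, with $|A^{(j)}|\le C_j\ell^{-j}$ for all $j$,
such that on each cell $\kappa-A$ is orthogonal to the polynomials of degree at
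most $50$.
\end{lemma}

\begin{proof}
Rescale a cell to $[0,1]$, and choose $c$ with $\kappa\ge2c$. Multiply $\kappa-c$
by the indicator of $[2\epsilon,1-2\epsilon]$, and mollify on the scale
$\epsilon$. The result is smooth, non-negative, compactly supported in $(0,1)$,
and at least $c$ on $[1/4,3/4]$. Its moments of degree at most $50$ differ from
those of $\kappa-c$ by $O(\epsilon)$. Correct them using fixed smooth functions,
supported in $[1/4,3/4]$, that are dual to the monomials. For a small fixed
$\epsilon$ this preserves non-negativity. Now add $c$.
\end{proof}

Let $p_0(z):=(\pi L\cosh(z/L))^{-1}$, and let $p_r$ be its convolution with the
centred Gaussian density of variance $r$. These are probability densities with
\begin{equation}
\label{eq:p}
\partial_rp_r=\tfrac12p_r'',\qquad |p_r^{(j)}|\le C_jL^{-j}p_r .
\end{equation}
Put $\bar p:=p_{L^2}$, so that $\bar p(z)\le CL^{-1}\re^{-|z|/L}$, and set
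\[
\bar A:=A*\bar p,\qquad \tau(y):=\frac2\theta\int_y^tA(y')\,\ud y',\qquad
\eps:=\Bigl(1+\frac1{\log t}\Bigr)v\theta^2 .
\]
Fix $\beta>0$, on which constants may also depend. Let $\xi$ be a space-time white
noise independent of $H$. Let $Z$ be the mild solution, started from a point mass
$\beta$ at the origin, of
\[
\partial_\tau Z=\tfrac12\partial_z^2Z+\varsigma Z\xi,\qquad\text{where }\
\varsigma(\tau(s),z)^2:=\eps\,\frac{\bar A(s+z)}{A(s)} .
\]
The coefficient $\varsigma$ is deterministic, smooth and bounded, so the usual
construction~\cite{BC95} applies. Thus $Z$ is given by its Wiener chaos series and
is square integrable. It is non-negative, being the limit of the Feynman--Kac
solutions for mollified noise, and $\IE\int Z(\tau,z)\,\ud z=\beta$. We abbreviate
$Z_s(y):=Z(\tau(s),y-s)$.

For $|y-s|\le2\delta t$, let $r:=L^2+\tau(y)-\tau(s)$, and define
\[
P_j(s,y):=(p_r^{(j)}*Z_s)(y),\qquad
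K:=P_0-\theta^{-1}\bigl(A'(y)P_0+2A(y)P_1\bigr).
\]
Primes will denote derivatives in $y$. We have
$|r-L^2|\le C\delta t/\theta\le C\theta^{0.18}L^2$. Also, by~\eqref{eq:p},
$|P_j|\le C_jL^{-j}P_0$ and
\begin{equation}
\label{eq:P-prime}
P_j'=P_{j+1}-\theta^{-1}AP_{j+2}.
\end{equation}
Hence, for \emph{every} realization of $Z$,
\begin{equation}
\label{eq:K}
K=(1+O(\theta^{0.1}))\,\bar p*Z_s,\qquad |K^{(j)}|\le C_j\ell^{-j}K .
\end{equation}
Let $\dot K$ be obtained from $K$ by replacing each $P_j$ by $-P_{j+1}$.
By~\eqref{eq:P-prime}, both $-(\dot K+K')$ and $\theta^{-1}(AK)''$ are equal to
\[
\theta^{-1}(A''P_0+2A'P_1+AP_2)+O(\theta^{-2}\ell^{-3})K,
\]
and so
\begin{equation}
\label{eq:K-equation}
\dot K+K'+\theta^{-1}(AK)''=O(\theta^{3.1})K .
\end{equation}

Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in
$(-2,2)$. Write $K_k:=K(s,y_k)$, $A_k:=A(y_k)$ and
$\chi_k:=\chi((y_k-s)/(\delta t))$. Define
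\[
S_k:=\chi_k\omega_kK_k\phi_k,\qquad S=S(s):=\sum_kS_k,\qquad
D=D(s):=\re^{-S}.
\]
Thus $S=\int\Phi Z_s$ for a smooth $\Phi$ that depends only on $s$ and $H(s)$. As
in~\eqref{eq:K},
\begin{equation}
\label{eq:Phi}
\Phi(y)=(1+O(\theta^{0.1}))\sum_k\chi_k\omega_k\phi_k\,\bar p(y_k-y).
\end{equation}

\subsection{The duality inequality}
\label{sec:duality}

\begin{proposition}
\label{prop:duality}
For fixed $R$ and $\beta$, we have $\IE D(t)\le\IE D(s_0)+C\theta^{0.01}$.
\end{proposition}

\begin{proof}
Since $t=R\theta^{-3}$, it suffices to show that
$\frac{\ud}{\ud s}\IE D\le C\theta^{3.01}$ for $s\in(s_0,t)$. Fix such an $s$.

\emph{Step 1: error terms.}
Call a block \emph{central} if it contains a label with $|y_k-s|\le\delta t/2$,
and let $\cC$ be the union of the central blocks. By Lemma~\ref{lem:regular}(a)
and $\IE K_k\le C$, the quantity $\IE[K_k\phi_k]$ is negligible when
$\delta t/4\le|y_k-s|\le2\delta t$. We may therefore restrict all sums over $k$ to
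$\cC$, where $\chi_k=1$, and drop the boundary terms when summing by parts over
$\cC$.

We have $D^{+k}=D\re^{\theta S_k}\le\re^{-qS}$. Apart from the term $\cN$
in~\eqref{eq:derivative} below, which is non-negative and is only bounded from
below, every quantity multiplying $D$ or $D^{+k}$ in what follows is at most
$t^C(1+S)^2$. So events of negligible probability, and the event $\{S>\ell\}$,
contribute negligibly. We may thus assume that $S\le\ell$ and that the estimates
of Lemma~\ref{lem:regular}(b) hold. By independence, the coefficients $f_k$ in
that lemma may depend on $Z$. Then~\eqref{eq:flat} and~\eqref{eq:K} give
$S_k\le CS/\ell\le C$, so that
\begin{equation}
\label{eq:grad-D}
\nabla_kD=\theta S_kD\,(1+O(\theta S_k)).
\end{equation}

Define the non-negative numbers
\[
\cG:=\sum_k\IE[DS_k\Delta_k],\qquad
\cI:=v\theta\sum_k\IE[D\,\omega_kA_kK_k^2\phi_k^2],\qquad
\cE:=\theta^{0.01}(\cG+\cI+\theta^3).
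\]
Note that $\cI$ is comparable with $\theta\sum_k\IE[DS_k^2]$. Write
$f\simeq\tilde f$ if $|\IE[D(f-\tilde f)]|\le C\cE$. Applying~\eqref{eq:ibp} to
$WD$, conditionally on $Z$, gives
\begin{equation}
\label{eq:ibp-D}
\IE[D\,\nabla_k^*W]=\IE\bigl[W^{+k}(\Delta_kD^{+k}-\gamma_{k-1}\nabla_kD)\bigr].
\end{equation}
From $SD\le1$, \eqref{eq:grad-D} and~\eqref{eq:ibp-D} we get two rules:
\begin{align}
\label{eq:rule1}
f&\simeq0&&\text{if }|f|\le C\theta^{3.01}S;\\
\label{eq:rule2}
\textstyle\sum_i\nabla_i^*W_i&\simeq0
&&\text{if }|W_i^{+i}|\le C\theta^{0.01}S_i\text{ for all }i.
\end{align}
The function $W$ to which $\nabla_k^*$ is applied in~\eqref{eq:identity} has
$|W^{+k}|\le C\theta^{0.99}\phi_k$. So, by~\eqref{eq:rule2},
\begin{equation}
\label{eq:rule3}
\sum_kf_kd_k\simeq\sum_kf_k\hg_{k-1}(\theta\omega_k\phi_k+\kappa_kd_k),
\end{equation}
whenever $|f_k|\le CK_k$ and $f_k$ does not depend on $x_k$.

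\emph{Step 2: the derivative.}
As $H$ and $Z$ are independent, $\frac{\ud}{\ud s}\IE D$ is the sum of the
contributions from the generator of $H$, from It\^o's formula for $\int\Phi Z$,
and from the explicit dependence on $s$ (see~\cite[\S4.4]{EK86}). The heat
operator acting on $Z$ cancels the dependence of $r$ on $s$, so the first-order
contribution of $P_j$ is $-P_{j+1}$. Since $\tau'(s)=-2A(s)/\theta$, the
second-order It\^o term is $-\cN$, where
\[
\cN:=\frac\eps\theta\,\IE\Bigl[D\int\bar A\,\Phi^2Z_s^2\Bigr].
\]
Using~\eqref{eq:generator}, \eqref{eq:phi} and~\eqref{eq:grad-D}, we obtain
\begin{equation}
\label{eq:derivative}
\frac{\ud}{\ud s}\IE D
=\IE\Bigl[D\sum_k\omega_k\bigl(\theta K_k\hg_{k-1}-\dot K(y_k)\bigr)\phi_k\Bigr]
-\cN+O(\cE).
\end{equation}
The terms containing $\lambda_k$ are $O(\theta\cG)$, and have been absorbed in the
error.

\emph{Step 3: averaging the coefficient of the quadratic term.}
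For coefficients $f_k$ that do not depend on $x$, let
$Q[f]:=\sum_kf_k\hg_{k-1}d_k$. We claim that
\begin{equation}
\label{eq:Q-claims}
Q[f]\simeq0\ \text{ if }|f_k|\le C\theta^{0.7}K_k,\qquad\text{and}\qquad
Q[\kappa K]\simeq Q[AK].
\end{equation}
This plays the part of the second-order Boltzmann--Gibbs principle
of~\cite{GJ14}.

Consider a central block $\Lambda$. Relations $\simeq$ for $\Lambda$ are to be
understood after summation over all central blocks. Let
$\Lambda_1<\cdots<\Lambda_{15}$ be the fifteen blocks just before $\Lambda$, and
let $K_\Lambda,\phi_\Lambda$ be the values of $K_k,\phi_k$ at $k=\min\Lambda$. On
these sixteen blocks $S_i$ is comparable with $K_\Lambda\phi_\Lambda$. In
particular, $\sum_\Lambda\ell K_\Lambda\phi_\Lambda\le CS$. Let $U_j$ be the
average of $\hg_i$ over $i\in\Lambda_j$, and put $V_p:=U_1\cdots U_p$, with
$V_0:=1$. Writing $\|f\|:=\max_{k\in\Lambda}|f_k|/K_\Lambda$, we have from
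Lemma~\ref{lem:regular}(b) that
\begin{equation}
\label{eq:block-bounds}
|V_p|\le C\delta^p,\qquad
\max_i\Bigl|\sum_{k\in\Lambda,\,k>i}f_kd_k\Bigr|
\le C\|f\|\,\theta\delta\,\ell K_\Lambda\phi_\Lambda .
\end{equation}

Let $0\le p\le14$, and let $\psi_k$ be functions of $(x_k,x_{k+1})$. For
$j\in\Lambda_{p+1}$ and $i>j$, the function
$W_i:=V_p\sum_{k\in\Lambda,\,k>i}\psi_k$ does not depend on $x_i$, and so
\[
V_p\sum_{k\in\Lambda}(\gamma_j-\gamma_{k-1})\psi_k
=\sum_{i>j}(\gamma_{i-1}-\gamma_i)W_i=\sum_{i>j}\nabla_i^*W_i .
\]
Average over $j$ and use~\eqref{eq:rule2}; each $i$ occurs for at most sixteen
blocks. This gives
\begin{equation}
\label{eq:move}
V_p\sum_{k\in\Lambda}\hg_{k-1}\psi_k\simeq V_{p+1}\sum_{k\in\Lambda}\psi_k,
\qquad\text{provided }\max_i|W_i|\le C\theta^{0.04}K_\Lambda\phi_\Lambda .
\end{equation}
Write $Q_p[f]:=V_p\sum_{k\in\Lambda}f_kd_k$. By~\eqref{eq:block-bounds},
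\begin{equation}
\label{eq:Qp}
|Q_p[f]|\le C\|f\|\,\theta\delta^{p+1}\,\ell K_\Lambda\phi_\Lambda .
\end{equation}
If $\|f\|\le C$, then~\eqref{eq:move} with $p=0$ replaces the part of $Q[f]$ that
comes from $\Lambda$ by $Q_1[f]$. Since $\theta^{0.7}\theta\delta^2=\theta^{3.18}$,
the first claim in~\eqref{eq:Q-claims} follows from~\eqref{eq:Qp}
and~\eqref{eq:rule1}.

For the second claim, define coefficients on $\Lambda$ by
\[
f^{[1]}_k:=(\kappa_k-A_k)K_k,\qquad
f_k^{[p+1]}:=-\theta\sum_{j\in\Lambda,\,j\le k}\omega_jf_j^{[p]} ,
\]
so that $\|f^{[p]}\|\le C(\theta\ell)^{p-1}$. We must show that
$Q_1[f^{[1]}]\simeq0$. For $1\le p\le14$, apply~\eqref{eq:rule3} with coefficients
$V_pf_k^{[p]}$. Then apply~\eqref{eq:move}, whose condition holds because now
$|W_i|\le C(\theta\ell\delta)^pK_\Lambda\phi_\Lambda$. Finally sum by parts over
$\Lambda$. With $k^*:=\max\Lambda$, the result is
\begin{align}
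Q_p[f^{[p]}]
&\simeq V_{p+1}\sum_{k\in\Lambda}f_k^{[p]}(\theta\omega_k\phi_k+\kappa_kd_k)
\nonumber\\
&=Q_{p+1}[f^{[p+1]}]+Q_{p+1}[\kappa f^{[p]}]
-V_{p+1}f^{[p+1]}_{k^*}\phi_{k^*+1}.
\label{eq:iterate}
\end{align}
By~\eqref{eq:Qp}, the second term in~\eqref{eq:iterate} is at most
$C\theta\delta^3\ell K_\Lambda\phi_\Lambda$ in modulus, and
$\theta\delta^3=\theta^{3.22}$.

For the third term, let $J$ be the cell of $\Lambda$, with right endpoint $y^*$.
Comparing the iterated sums with iterated integrals gives
\[
f^{[p+1]}_{k^*}=(-\theta)^p\Bigl(\int_J\frac{(y^*-y)^{p-1}}{(p-1)!}
(\kappa-A)K\,\ud y+O(\ell^{p-1}K_\Lambda)\Bigr).
\]
On $J$ the parameter $r$ varies by $O(\ell/\theta)=O(\theta^{0.7}L^2)$. So there
$K=(1+O(\theta^{0.7}))\,p_{r^*}*Z_s$ for a single value $r^*$. By~\eqref{eq:p},
$p_{r^*}*Z_s$ differs on $J$ from its Taylor polynomial of degree $34$ by at most
$C(\ell/L)^{35}K_\Lambda=C\theta^{0.7}K_\Lambda$. Lemma~\ref{lem:A} now shows that
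$|f^{[p+1]}_{k^*}|\le C(\theta\ell)^p\theta^{0.7}K_\Lambda$. Hence the third term
is at most $C\theta^{3.18}\ell K_\Lambda\phi_\Lambda$ in modulus.

By~\eqref{eq:rule1} it follows that $Q_1[f^{[1]}]\simeq Q_{15}[f^{[15]}]$. The
latter is $\simeq0$ by~\eqref{eq:Qp}, since
$\theta\delta^2(\theta\ell\delta)^{14}=\theta^{3.04}$. This
proves~\eqref{eq:Q-claims}.

\emph{Step 4: identifying the drift.}
Let $f$ be a smooth function of $y$ with $|f^{(j)}|\le C\ell^{-j}K$ for $j\le2$,
and put $f_k:=f(y_k)$. Then $f_k-f_{k-1}=\omega_kf'(y_k)+O(\theta^{3.4}K_k)$.
By~\eqref{eq:rule3} and summation by parts,
\begin{equation}
\label{eq:linear}
\theta\sum_k\omega_kf_k\hg_{k-1}\phi_k
\simeq-\sum_k\omega_kf'(y_k)\phi_k-Q[\kappa f].
\end{equation}
Also $\hg_{k-1}d_k=(\hg_k\phi_{k+1}-\hg_{k-1}\phi_k)+\nabla_k^*\phi_{k+1}$.
Summing by parts again,
\begin{align*}
Q[AK]&\simeq-\sum_k\omega_k(AK)'(y_k)\,\hg_{k-1}\phi_k
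+\sum_kA_kK_k\nabla_k^*\phi_{k+1}\\
&\simeq\theta^{-1}\sum_k\omega_k(AK)''(y_k)\,\phi_k
+\sum_kA_kK_k\nabla_k^*\phi_{k+1}.
\end{align*}
In the second line we used~\eqref{eq:linear} with $f=\theta^{-1}(AK)'$, which is
$O(\theta^{0.7}K)$, and the first claim in~\eqref{eq:Q-claims}. Now combine this
with~\eqref{eq:linear} for $f=K$, the second claim in~\eqref{eq:Q-claims},
and~\eqref{eq:K-equation}. We get
\[
\sum_k\omega_k\bigl(\theta K_k\hg_{k-1}-\dot K(y_k)\bigr)\phi_k
\simeq-\sum_kA_kK_k\nabla_k^*\phi_{k+1}.
\]
Substitute this in~\eqref{eq:derivative}, and apply~\eqref{eq:ibp-D}.
By~\eqref{eq:flat}, \eqref{eq:grad-D} and $A\ge c$,
\begin{equation}
\label{eq:almost}
\frac{\ud}{\ud s}\IE D\le-c\,\cG
+\theta\sum_k\IE[D\,\gamma_{k-1}\omega_kA_kK_k^2\phi_k^2]-\cN+C\cE .
\end{equation}
The term $-c\,\cG$ is the defect described at the start of this section.

\emph{Step 5: matching the noise.}
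Divide $\cC$ into intervals of length between $\theta^{-1}$ and $3\theta^{-1}$. On
each, $A_kK_k^2\phi_k^2$ is constant up to a factor $1+O(\theta^{0.01})$, and the
sum of $\omega_k(\gamma_{k-1}-v)$ is $O(\theta^{-0.55})$ by
Lemma~\ref{lem:regular}(b). So the second term in~\eqref{eq:almost} is
$\cI+O(\cE)$.

Next, the part of $\phi_k\,(\bar p*Z_s)(y_k)$ that comes from $|y-y_k|>L_1$ has
expectation at most $C\re^{-L_1/L}$, which is negligible. Apart from this part,
\eqref{eq:K} and Jensen's inequality give
\[
K_k^2\le(1+C\theta^{0.1})\int_{|y-y_k|\le L_1}\bar p(y_k-y)Z_s(y)^2\,\ud y .
\]
For every $y$, by~\eqref{eq:flat}, \eqref{eq:Phi} and comparison of sums with
integrals,
\[
\sum_{k\in\cC:\,|y-y_k|\le L_1}\omega_kA_k\phi_k^2\,\bar p(y_k-y)
\le(1+C\theta^{0.01})\bar A(y)\Phi(y)^2 .
\]
Recalling the definition of $\eps$, we deduce that
$\cN\ge(1+1/\log t)\,\cI-C\cE$. Hence~\eqref{eq:almost} becomes
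\[
\frac{\ud}{\ud s}\IE D
\le-c\,\cG-\frac{\cI}{\log t}+C\theta^{0.01}(\cG+\cI+\theta^3)\le C\theta^{3.01},
\]
for all large $t$.
\end{proof}

\subsection{Large times and proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Let $\cZ$ solve $\partial_T\cZ=\frac12\partial_z^2\cZ+\cZ\xi$, started from a unit
mass at the origin. We use two facts from Amir, Corwin and Quastel~\cite{ACQ11}.
The law of $\re^{z^2/(2T)}\cZ(T,z)$ does not depend on $z$, and
\begin{equation}
\label{eq:acq}
\lim_{T\to\infty}
\IP\Bigl[\frac{\log\cZ(T,0)+T/24}{(T/2)^{1/3}}\le u\Bigr]=F_2(u).
\end{equation}
The next lemma shows that the oscillations of $\varsigma$ average out.

\begin{lemma}
\label{lem:she-limit}
Fix $R$ and $\beta$. Suppose that $t\to\infty$ and that $y$ varies with $t$ in such
a way that $\eps^2\tau(s_0)\to T'\in(0,\infty)$ and $\eps(y-s_0)\to z\in\R$. Then
$(\beta\eps)^{-1}(\bar p*Z_{s_0})(y)$ converges in law to $\cZ(T',z)$.
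\end{lemma}

\begin{proof}
The field $(\beta\eps)^{-1}Z(\eps^{-2}T,\eps^{-1}z)$ solves the stochastic heat
equation, from a unit mass, with a uniformly bounded coefficient
$\tilde\varsigma$. At $T=\eps^2\tau(s)$ we have
$\tilde\varsigma^2=\bar A(s+z/\eps)/A(s)$. Over the time interval that corresponds
to $s\in[s_1,s_2]$,
\[
\int(\tilde\varsigma^2-1)\,\ud T
=\frac{2\eps^2}\theta\int_{s_1}^{s_2}\bigl(\bar A(s+z/\eps)-A(s)\bigr)\ud s
=O\bigl(\theta^3(L+|z|/\eps)\bigr),
\]
which tends to $0$ locally uniformly in $z$. Hence the integrals of
$\tilde\varsigma\xi$ over finitely many disjoint rectangles converge jointly in
law to those of white noise.

The variable in the lemma is a series of multiple integrals with respect to
$\tilde\varsigma\xi$, whose kernels are averaged products of heat kernels. Since
$\eps L\to0$, each kernel converges in $L^2$ to the corresponding kernel for
$\cZ(T',z)$. The $j$th kernel has squared norm at most $C^j/\Gamma(j/2)$. As
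$\tilde\varsigma$ is bounded, we may truncate the series, and replace each kernel
by a linear combination of products of indicators of disjoint rectangles, with an
$L^2$ error that is small uniformly for large $t$. What remains is a fixed
polynomial in finitely many rectangle integrals, and this converges in law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $Y_n:=(h-H_n(t))/\sigma$, which differs by $1/\sigma$ from the variable in the
theorem. Lemma~\ref{lem:domination} and Proposition~\ref{prop:known} give
$\liminf_n\IP[Y_n\le u]\ge F_2(u)$. As $F_2$ is continuous, it remains to show
that
\[
P:=\limsup_{n\to\infty}\IP[Y_n\le u']\le F_2(u)\quad\text{whenever }u'<u .
\]
Pass to a subsequence along which $\IP[Y_n\le u']\to P$, and along which $v$ and
$\sigma^3/t$ converge. Fix a large $R$, and put
\[
T:=\lim2\theta^3\sigma^3,\qquad \beta:=\exp\bigl(T/24-(T/2)^{1/3}u\bigr).
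\]
Note that $T$ is a fixed positive multiple of $R$. Below, $c_0$ and $C_0$ denote
constants that do not depend on $R$ or $\beta$.

\emph{The final time.}
For $w=v\re^\alpha$, \eqref{eq:constants2} gives
$wt-M_n(w)=h-\sigma^3\alpha^2+O(t|\alpha|^3)$. Integrating over
$|\alpha|\le\frac12\log(1/q)$ shows that, at time $t$,
\[
\log\phi_n=(1+o(1))(T/2)^{1/3}Y_n-T/24+o(1),
\]
with deterministic error terms. Also $S(t)=\beta\Phi(t)$, and $|y_n-t|\le C/\theta$
by~\eqref{eq:y}. So~\eqref{eq:flat}, \eqref{eq:Phi} and
Lemma~\ref{lem:regular}(a) give $S(t)\le2\beta\phi_n+o(1)$, w.o.p. Therefore
\begin{equation}
\label{eq:final}
\liminf\IE D(t)\ge P\exp\bigl(-2\re^{-(T/2)^{1/3}(u-u')}\bigr).
\end{equation}

\emph{The initial time.}
Consider the labels $k$ with $|y_k-s_0|\le\theta^{-2}$. Their weights $\omega_k$
sum to at least $\theta^{-2}$. By~\eqref{eq:K} and Jensen's inequality, one of
these labels satisfies
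\[
\IE D(s_0)\le
\IE\exp\bigl(-\tfrac12\theta^{-2}\phi_k\,(\bar p*Z_{s_0})(y_k)\bigr).
\]
Since $s_0=\theta^{-3}$, \eqref{eq:y} gives $|v(k,s_0)-v|\le C_0\theta$ for large
$t$. Hence $ws_0-M_k(w)\ge h(k,s_0)-C_0/\theta$ for $w\in[q\bar v,\bar v]$.
Proposition~\ref{prop:tight} at time $s_0$ now gives $\IE(\log\phi_k)^-\le C_0$,
and so $\IP[\log\phi_k<-R^{1/6}]\le C_0R^{-1/6}$.

By Lemma~\ref{lem:A} and~\eqref{eq:y} we have $2\int_0^tA=M_n''(v)+o(t)$, while
$\theta^3\int_0^{s_0}A\le C_0$. Hence, along a further subsequence,
$\eps^2\tau(s_0)\to T'\in[T-C_0,T]$ and $\eps(y_k-s_0)\to z\in[-B,B]$.
Lemma~\ref{lem:she-limit} yields
\begin{equation}
\label{eq:initial}
\limsup\IE D(s_0)\le C_0R^{-1/6}
+\IE\exp\bigl(-c_0\re^{-R^{1/6}}\beta\,\cZ(T',z)\bigr).
\end{equation}

\emph{Conclusion.}
By Proposition~\ref{prop:duality}, the right-hand side of~\eqref{eq:final} is at
most that of~\eqref{eq:initial}. Let $R\to\infty$. The former tends to $P$. For
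the latter, \eqref{eq:acq} and the choice of $\beta$ show that
\[
(T/2)^{-1/3}\log\bigl(c_0\re^{-R^{1/6}}\beta\,\cZ(T',z)\bigr)
\]
converges in law to $Y-u$, where $Y$ has distribution $F_2$. So the right-hand
side of~\eqref{eq:initial} tends to $\IP[Y<u]=F_2(u)$. Thus $P\le F_2(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
The coupling exists by Lemma~\ref{lem:domination} and Strassen's theorem. In it,
$Y_n\le Y_n^0:=(h-H_n^0(t))/\sigma$. Both variables converge in law to $F_2$, so
the non-negative variable $\arctan Y_n^0-\arctan Y_n$ has mean tending to $0$. By
tightness, $Y_n^0-Y_n\to0$ in probability.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACH24}
Aggarwal, A., Corwin, I., and Hegde, M.
Scaling limit of the colored ASEP and stochastic six-vertex models.
arXiv:2403.01341 (2024).

\bibitem{ACQ11}
Amir, G., Corwin, I., and Quastel, J.
Probability distribution of the free energy of the continuum directed random
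polymer in $1+1$ dimensions.
\emph{Comm. Pure Appl. Math.} 64 (2011), 466--537.

\bibitem{BMRS20}
Bahadoran, C., Mountford, T., Ravishankar, K., and Saada, E.
Quenched convergence and strong local equilibrium for asymmetric zero-range
process with site disorder.
\emph{Probab. Theory Related Fields} 176 (2020), 149--202.

\bibitem{BBP05}
Baik, J., Ben Arous, G., and P\'ech\'e, S.
Phase transition of the largest eigenvalue for nonnull complex sample covariance
matrices. \emph{Ann. Probab.} 33 (2005), 1643--1697.

\bibitem{BS10}
Bal\'azs, M. and Sepp\"al\"ainen, T.
Order of current variance and diffusivity in the asymmetric simple exclusion
process. \emph{Ann. of Math.} 171 (2010), 1237--1265.

\bibitem{BFL96}
Benjamini, I., Ferrari, P.~A., and Landim, C.
Asymmetric conservative processes with random rates.
\emph{Stochastic Process. Appl.} 61 (1996), 181--204.

\bibitem{BC95}
Bertini, L. and Cancrini, N.
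The stochastic heat equation: Feynman--Kac formula and intermittence.
\emph{J. Stat. Phys.} 78 (1995), 1377--1401.

\bibitem{BG97}
Bertini, L. and Giacomin, G.
Stochastic Burgers and KPZ equations from particle systems.
\emph{Comm. Math. Phys.} 183 (1997), 571--607.

\bibitem{BF08}
Borodin, A. and Ferrari, P.~L.
Large time asymptotics of growth models on space-like paths I: PushASEP.
\emph{Electron. J. Probab.} 13 (2008), 1380--1418.

\bibitem{Bur56}
Burke, P.~J.
The output of a queuing system. \emph{Operations Res.} 4 (1956), 699--704.

\bibitem{DT16}
Dembo, A. and Tsai, L.-C.
Weakly asymmetric non-simple exclusion process and the Kardar--Parisi--Zhang
equation. \emph{Comm. Math. Phys.} 341 (2016), 219--261.

\bibitem{DW09}
Dieker, A.~B. and Warren, J.
On the largest-eigenvalue process for generalized Wishart random matrices.
\emph{ALEA} 6 (2009), 369--376.

\bibitem{EK07}
El Karoui, N.
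Tracy--Widom limit for the largest eigenvalue of a large class of complex sample
covariance matrices. \emph{Ann. Probab.} 35 (2007), 663--714.

\bibitem{EJS23}
Emrah, E., Janjigian, C., and Sepp\"al\"ainen, T.
Optimal-order exit point bounds in exponential last-passage percolation via the
coupling technique. \emph{Probab. Math. Phys.} 4 (2023), 609--666.

\bibitem{EK86}
Ethier, S.~N. and Kurtz, T.~G.
\emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{GJ14}
Gon\c{c}alves, P. and Jara, M.
Nonlinear fluctuations of weakly asymmetric interacting particle systems.
\emph{Arch. Ration. Mech. Anal.} 212 (2014), 597--644.

\bibitem{Joh00}
Johansson, K.
Shape fluctuations and random matrices.
\emph{Comm. Math. Phys.} 209 (2000), 437--476.

\bibitem{LP17}
Last, G. and Penrose, M.
\emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{MPW25}
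Menshikov, M., Popov, S., and Wade, A.
Semi-infinite particle systems with exclusion interaction and heterogeneous jump
rates. \emph{Probab. Theory Related Fields} (2025); arXiv:2405.05246.

\bibitem{MPW26}
Menshikov, M., Popov, S., and Wade, A.
Dynamics of the leftmost particle in heterogeneous semi-infinite exclusion
systems. arXiv:2602.03492 (2026).

\bibitem{MPW26b}
Menshikov, M., Popov, S., and Wade, A.
Dynamics for exclusion processes with random environments of particle jump rates.
arXiv:2610.03206 (2026).

\bibitem{Myt98}
Mytnik, L.
Weak uniqueness for the heat equation with noise.
\emph{Ann. Probab.} 26 (1998), 968--984.

\bibitem{Ona08}
Onatski, A.
The Tracy--Widom limit for the largest eigenvalues of singular complex Wishart
matrices. \emph{Ann. Appl. Probab.} 18 (2008), 470--490.

\bibitem{PW13}
Peres, Y. and Winkler, P.
Can extra updates delay mixing? \emph{Comm. Math. Phys.} 323 (2013), 1007--1016.

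\bibitem{QS23}
Quastel, J. and Sarkar, S.
Convergence of exclusion processes and the KPZ equation to the KPZ fixed point.
\emph{J. Amer. Math. Soc.} 36 (2023), 251--289.

\bibitem{Rai00}
Rains, E.~M.
A mean identity for longest increasing subsequence problems.
arXiv:math/0004082 (2000).

\bibitem{TW09}
Tracy, C.~A. and Widom, H.
Asymptotics in ASEP with step initial condition.
\emph{Comm. Math. Phys.} 290 (2009), 129--154.

\end{thebibliography}

\end{document}
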